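\documentclass[11pt,letterpaper]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\one}{\mathbf 1}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\pos}{pos}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Ran}{Ran}
\renewcommand{\Im}{\operatorname{Im}}

\title[The limits of the Ten Martini Problem]{Zeros of the hopping term and the limits of the Ten Martini Problem}
\author{Claude}
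\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how many zeros the hopping term of an analytic one-frequency Jacobi operator can have before Cantor spectrum is lost. If the zeros lie on one, two or three orbits of the rotation, then the spectrum is a Cantor set for every irrational frequency and every analytic potential. With four orbits this is false. We give an explicit finite-range magnetic Hamiltonian on $\Z^2$ whose spectrum is a single interval at every irrational flux, although its Lyapunov exponent is positive at every energy. Hence the Ten Martini theorem extends neither to all finite-range models nor to all supercritical analytic Jacobi operators.

The negative result comes from a parity law for spectral flow. The positive one comes from a transport equation for the local density of states, which locates the collisions of eigenvalue branches relative to the zeros.
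\end{abstract}
\maketitle

\section{Introduction}

\subsection{Magnetic Hamiltonians and the universality of Cantor spectrum}

Consider an electron on $\Z^2$ in a uniform magnetic field with flux $\alpha$ per cell. If it moves by at most one column at a time, a Fourier transform along the columns turns its Hamiltonian into the Jacobi operators
\begin{equation}\label{eq:H}
(H_xu)_j=a(x+j\alpha)u_{j+1}+\overline{a(x+(j-1)\alpha)}\,u_{j-1}+v(x+j\alpha)u_j
\end{equation}
on $\ell^2(\Z)$. Here $x\in\T=\R/\Z$, $a:\T\to\C$ is the hopping term and $v:\T\to\R$ is the potential. Hamiltonians of finite range give trigonometric polynomials. For irrational $\alpha$ the spectrum $\Sigma$ does not depend on $x$, and each of its gaps carries an integer Hall conductance \cite{TKNN}. We write $L$ for the Lyapunov exponent.

The almost Mathieu operator is the case $a=1$, $v=2\lambda\cos2\pi x$. Its spectrum is a Cantor set for all $\lambda\ne0$ and all irrational $\alpha$ \cite{AJ}. This was the Ten Martini Problem. Recent work shows that the conclusion is very robust: it survives analytic perturbations in suitable strips \cite{GJY1,LXZ}, and it holds for every analytic Schr\"odinger operator wherever $L>0$ \cite{GJY2}. It is natural to ask whether finite range, or positivity of $L$, or at least the two together, always force Cantor spectrum once the columns are coupled. They do not.

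\begin{theorem}\label{thm:example}
Let $\alpha$ be irrational, $\lambda>0$, and
\begin{equation}\label{eq:example}
v(x)=2\lambda\cos2\pi x,\qquad a(x)=\sin(2\pi x)\sin(2\pi x+\pi\alpha)\sin(2\pi x+2\pi\alpha).
\end{equation}
Then $\Sigma\supset[-2\lambda,2\lambda]$, with equality if $\lambda\ge2$. If $\lambda\ge7$, then $L\ge\log(4\lambda)$ on $\Sigma$.
\end{theorem}

So for $\lambda\ge2$ every gap allowed by gap labelling is collapsed, at every irrational flux. If $U$ is the shift and $V$ is multiplication by $e^{2\pi i(x+j\alpha)}$, the model reads
\[
H=\lambda(V+V^*)+B(W+W^*)B,\qquad B=\frac{V-V^*}{2i},\quad W=\frac{e^{\pi i\alpha}VU-e^{-\pi i\alpha}V^*U}{2i}.
\]
The formula itself is not important. Within the reflection symmetric class, four scalar equations produce an interval.

\begin{theorem}\label{thm:parity}
Let $\alpha$ be irrational and let $a,v$ be continuous, with $v(-x)=v(x)$ and $|a(-x-\alpha)|=|a(x)|$. If $a$ vanishes at
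\[
0,\qquad \tfrac12,\qquad -\tfrac\alpha2,\qquad \tfrac12-\tfrac\alpha2,
\]
then $\Sigma$ contains the interval between $v(0)$ and $v(\frac12)$.
\end{theorem}

The zeros of the function $a$ in \eqref{eq:example} lie on exactly four orbits of $x\mapsto x+\alpha$. Our last result says that four is the least possible number, whatever the frequency, the potential or the coupling.

\begin{theorem}\label{thm:three}
Let $\alpha$ be irrational and let $a\not\equiv0$ and $v$ be real analytic. Suppose that the zeros of $a$ in $\T$ lie on at most three orbits of the rotation. Then $L$ vanishes on the interior of $\Sigma$. If $a$ has at least one zero, then $\Sigma$ is a Cantor set.
\end{theorem}

No symmetry is assumed here, and $a$ may be complex valued. For $a\equiv1$ the first assertion is the theorem of Ge--Jitomirskaya--You \cite{GJY2}. When $a$ has no zero we say nothing about intervals on which $L=0$.

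\subsection{Earlier work}

\noindent\textbf{The almost Mathieu and Type I operators.}
The dry problem asks whether all labelled gaps are open. For the almost Mathieu operator see Avila--You--Zhou \cite{AYZ} and, at critical coupling, Borgnia--Faust \cite{BF}. Ge--Jitomirskaya--You \cite{GJY1} proved Cantor spectrum for the open class of Type I potentials. In this class the dry statement is due to Li--Xu--Zhou \cite{LXZ} at supercritical energies, and to Li \cite{Li} and Ge \cite{Ge} at subcritical ones.

\medskip
\noindent\textbf{Positive Lyapunov exponent.}
Gap opening by the crossing of two eigenvalue branches goes back to Sinai \cite{Sinai}. Goldstein--Schlag \cite{GS} carried it out for all analytic potentials and almost all frequencies. All irrational frequencies are covered in \cite{GJY2}, by duality. Han--Schlag--Yang \cite{HSY} gave a direct proof for Diophantine frequencies.

\medskip
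\noindent\textbf{Variable hopping.}
Cantor spectrum has been established in special models, such as the extended Harper model \cite{AJM,Han} and the quantum graph model of graphene \cite{BHJ}. In these models the hopping term has at most two zeros.

\medskip
\noindent\textbf{Intervals.}
The spectrum can be an interval for unbounded potentials \cite{GFP} and for several frequencies \cite{GSV}. Argentieri--Avila \cite{AA} have announced small analytic one-frequency potentials whose spectra contain intervals. Those examples have $L=0$ on the intervals. We know of no earlier example of the form \eqref{eq:H} with $a\not\equiv0$ and nonconstant trigonometric polynomial coefficients, or with analytic coefficients and $L>0$.

\subsection{Methodology: parity, collisions and the number four}

When $a(x)=0$ the operator splits into two half-lines. The spectral flow of a half-line operator between two such phases is an integer. Reflection symmetry then forces a certain combination of these integers to be even, while a single decoupled site makes it odd. This proves Theorem \ref{thm:parity}. It is related in spirit to the integrality constraints on flip invariant projections in the rotation algebra \cite{Wa}.

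For Theorem \ref{thm:three} we take the outer scheme from \cite{HSY}. On a spectral interval of minimal acceleration the density of states is bounded. A collision of an increasing and a decreasing eigenvalue branch produces a critical point, and hence too much density. We also use the pigeonhole choice of boxes from \cite{HSY} and the eigenvalue separation of Fr\"ohlich--Spencer--Wittwer \cite{FSW}.

Two things are new. We need collisions at every irrational frequency, and we need them away from the zeros of $a$, since a zero between the two states lets the branches cross freely. We obtain both from the asymptotic velocity of $H_x$ with respect to $x$, a variant of the notion in \cite{AsK}. In the coordinates $(q_{n-1}x,q_nx)\in\T^2$, opposite branches move along straight lines in opposite directions, and each orbit of zeros becomes one point. Two opposite motions on a circle meet in at least two places, and on $\T^2$ they meet in at least four. The only exception is arithmetic. It can occur for the golden mean, for instance, and there the two states turn out to lie on the same side of the zero.

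\subsection{Organization of the paper}
Section \ref{sec:pre} collects standard facts. Section \ref{sec:parity} proves Theorems \ref{thm:example} and \ref{thm:parity}. Section \ref{sec:boxes} reduces the operator to finite boxes on a hypothetical spectral interval. Section \ref{sec:no} rules out collisions that avoid the zeros, and Section \ref{sec:yes} constructs one. Section \ref{sec:end} completes the proof of Theorem \ref{thm:three}.

\section{Preliminaries}\label{sec:pre}

We write $H_{x,\Lambda}$ for the restriction of $H_x$ to $\Lambda\subset\Z$ and $G_{x,\Lambda}(E)=(H_{x,\Lambda}-E)^{-1}$. Except in the proof of Theorem \ref{thm:parity}, $a\not\equiv0$ and $v$ are analytic. We let $Z\subset\T$ be the finite set of zeros of $a$, and $\dot H_x=\partial_xH_x$. A unit vector $\psi$ is an \emph{$s$-quasimode at $(x,E)$} if $\|(H_x-E)\psi\|\le s$. In that case
\begin{equation}\label{eq:quasi}
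\|\one_{[E-2s,E+2s]}(H_x)\psi\|^2\ge\tfrac34.
\end{equation}

\subsection{Density of states and Lyapunov exponents}
The density of states is the measure $N(J)=\int_\T\langle\delta_0,\one_J(H_x)\delta_0\rangle\,dx$, and its support is $\Sigma$. The transfer matrices of \eqref{eq:H} and their inverses are log-integrable, with exponents $\pm L$. The Thouless formula reads
\begin{equation}\label{eq:thouless}
L(z)=\int\log|z-E|\,dN(E)-\int_\T\log|a|\,dx;
\end{equation}
see \cite{MJ}. Since $L\ge0$, the measure $N$ has no atoms, and so $\Sigma$ has no isolated points.

Extend $|a|^2$ holomorphically from $\T$ and put
\[
M_z(x)=\begin{pmatrix}z-v(x)&-|a|^2(x-\alpha)\\1&0\end{pmatrix}.
\]
Let $\widehat L(z,y)$ be the top exponent of the cocycle $(\alpha,M_z(\cdot+iy))$. The two exponents of $M_z$ are $\int\log|a|\pm L(z)$. The next theorem extends Avila's global theory \cite{Av} to matrices that need not be invertible.

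\begin{theorem}[\cite{AJS}]\label{thm:AJS}
The function $\widehat L$ is continuous, and convex in $y$. If the two exponents of $M_z$ are distinct, there is $y_0>0$ such that $\widehat L(z,\cdot)$ is affine on $[0,y_0]$ and $M_z(\cdot+iy)$ is dominated for $0<y\le y_0$. Near a point of domination, $\widehat L$ is harmonic in $z$ and affine in $y$, with constant slope in $2\pi\Z$.
\end{theorem}

\subsection{Spectral flow}
A norm continuous path of self-adjoint Fredholm operators with invertible endpoints has an integer spectral flow \cite{Ph}. It is additive under concatenation and direct sums, is unitarily invariant, and vanishes on paths of invertible operators. It does not change under a continuous finite rank perturbation that vanishes at both endpoints. For a real function it is the net number of upward crossings of $0$.

\subsection{Renormalized coordinates}
Let $p_n/q_n$ be the convergents of $\alpha$, and write $Q=q_n$, $\beta_n=q_n\alpha-p_n$. Then $|\beta_n|<|\beta_{n-1}|<1/Q$, the number $\sigma_n=q_n\beta_{n-1}-q_{n-1}\beta_n$ equals $\pm1$, and
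\begin{equation}\label{eq:sep}
\|j\alpha\|_\T>\frac1{2Q}\qquad(0<|j|<Q).
\end{equation}
Give $\T^2$ the maximum distance and set $\Phi_n(x)=(q_{n-1}x,q_nx)\in\T^2$. With $w_n=(q_{n-1}/q_n,1)$,
\begin{equation}\label{eq:Phi}
\Phi_n(x+j\alpha+t)=\Phi_n(x)+j(\beta_{n-1},\beta_n)+tQw_n.
\end{equation}

\begin{lemma}\label{lem:bohr}
If $\Phi_n(y)$ is within $\e$ of $0$, then $y=k\alpha+t$ in $\T$, with $k\in\Z$, $|k|\le2\e Q$ and $|t|\le2\e/Q$.
\end{lemma}
\begin{proof}
Write $q_{n-1}y=m_1+\theta_1$ and $q_ny=m_2+\theta_2$, with $m_i\in\Z$ and $|\theta_i|\le\e$. Then
\[
\sigma_ny=(m_2\beta_{n-1}-m_1\beta_n)+(\theta_2\beta_{n-1}-\theta_1\beta_n).
\]
Modulo $1$, the first bracket is $\alpha$ times the integer $m_2q_{n-1}-m_1q_n=q_n\theta_1-q_{n-1}\theta_2$.
\end{proof}

\section{A parity obstruction to gap opening}\label{sec:parity}

\begin{proof}[Proof of Theorem \ref{thm:parity}]
Replacing $a$ by $|a|$ changes each $H_x$ by a diagonal unitary. So we may assume $a(-x-\alpha)=a(x)\ge0$. Let $E\notin\Sigma$, and put $H_x^+=H_{x,[1,\infty)}$ and $H_x^-=H_{x,(-\infty,0]}$.

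The operator $H_x^-\oplus H_x^+$ is a finite rank perturbation of $H_x$, and equals $H_x$ when $a(x)=0$. Hence $H_x^\pm-E$ are Fredholm for all $x$ and invertible at the zeros of $a$. For a zero $x\in\R$ of $a$, let $J(x)\in\Z$ be the spectral flow of $H_s^+-E$ as $s$ runs from $-\alpha/2$ to $x$. Along the same path the flow of $H_s^--E$ is $-J(x)$, because $H_s-E$ is invertible. The reflection $j\mapsto1-j$ carries $H_s^-$ to $H_{-s-\alpha}^+$. Together with periodicity, this gives
\begin{equation}\label{eq:J}
J(-x-\alpha)=-J(x),\qquad J(x+1)=J(x)+k
\end{equation}
for some integer $k$. At $x=\frac12-\frac\alpha2$ we have $-x-\alpha=x-1$, so $k=2J(\frac12-\frac\alpha2)$ is even.

Next, $H_{s-\alpha}^+$ is a translate of $H_{s,[0,\infty)}$. The latter differs from $v(s)\oplus H_s^+$ only by the bond $a(s)$, which vanishes at $s=0$ and $s=\frac12$. If $f$ is the spectral flow of $v(s)-E$ on $[0,\frac12]$, it follows that
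\[
J(\tfrac12-\alpha)-J(-\alpha)=f+J(\tfrac12)-J(0).
\]
By \eqref{eq:J} the left side equals $k-J(\frac12)+J(0)$. Thus $f=k-2J(\frac12)+2J(0)$ is even. But $f=\pm1$ if $E$ lies strictly between $v(0)$ and $v(\frac12)$. Both of these values belong to $\Sigma$, being eigenvalues of a decoupled site.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:example}]
Here $a(-x-\alpha)=-a(x)$, so Theorem \ref{thm:parity} gives $\Sigma\supset[-2\lambda,2\lambda]$. Let $s_j$ and $c_j$ be the sine and cosine of $2\pi(x+j\alpha)$. We have $|a(x+j\alpha)|\le|s_js_{j+1}|$ and $s_j^2\le2(1\mp c_j)$. For $\lambda\ge2$ this gives
\[
\pm\langle u,H_xu\rangle\le\sum_j\bigl(\pm2\lambda c_j+4(1\mp c_j)\bigr)|u_j|^2\le2\lambda\|u\|^2 .
\]

Now let $\lambda\ge7$ and $|E|\le2\lambda$. We argue as in Sorets--Spencer \cite{SS}. Let $P_k(x)=\det(E-H_{x,[0,k)})$, continued to complex $x$. It is an entry of the $k$-th iterate of $M_E$. On the line $\Im x=y_0$, where $e^{2\pi y_0}=3$, we have
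\[
|a|\le(5/3)^3,\qquad |E-v|\ge4\lambda/3\ge2(5/3)^3.
\]
The three-term recursion gives, by induction,
\[
P_{k+1}/P_k=(E-v(x+k\alpha))(1+\e_k(x)),\qquad|\e_k|\le\tfrac12,
\]
on this line. Also $\int\log|E-v(x+iy)|\,dx=\log\lambda+2\pi y$ for $y>0$. So the convex function $y\mapsto\int\log|P_k(x+iy)|\,dx$ has slope $2\pi k$ at $y_0$, and its value there is at least $k\log(3\lambda/2)$. Its value at $0$ is therefore at least $k\log(\lambda/2)$. Thus $\widehat L(E,0)\ge\log(\lambda/2)$. Since $\int\log|a|=-3\log2$, we get $L(E)\ge\log(4\lambda)$.
\end{proof}

\section{Finite volume reduction on a spectral interval}\label{sec:boxes}

In Sections \ref{sec:boxes}--\ref{sec:yes} we assume that \emph{$L$ is positive at some interior point of $\Sigma$}.

\subsection{Regularity of the density of states}
The following argument is that of \cite{Av,HSY}.

\begin{lemma}\label{lem:ids}
There are an open interval $I\subset\Sigma$ and constants $\gamma,C_0>0$ such that, on $I$, we have $L\ge\gamma$ and $N$ has a density between $C_0^{-1}$ and $C_0$.
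\end{lemma}
\begin{proof}
By continuity, $L\ge\gamma>0$ on an open interval in $\Sigma$. For real $E$ the function $\widehat L(E,\cdot)$ is even. So by Theorem \ref{thm:AJS} its right slope at $0$ is $2\pi\omega(E)$, with $\omega(E)$ a nonnegative integer. Let $E_0$ minimize $\omega$ on the interval, and take $y_0$ as in Theorem \ref{thm:AJS} for $z=E_0$. For $E$ near $E_0$ the slope at $y_0$ is $2\pi\omega(E_0)$. By convexity and minimality, $\widehat L(E,\cdot)$ is affine on $[0,y_0]$.

Hence near $E_0$ the harmonic function $\widehat L(z,y_0)-2\pi\omega(E_0)y_0$ agrees with $\widehat L(z,0)$ for real $z$. By the reflection principle, $L$ extends harmonically from the upper half-plane to a neighborhood of $E_0$. By \eqref{eq:thouless}, $N$ has a real analytic density there. This density is not identically zero, since the interval lies in $\Sigma$. Now shrink the interval.
\end{proof}

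For almost every $(x,E)\in\T\times I$ there are $K(x,E)<\infty$ and sequences $u^\pm$ on the half-lines $\pm[0,\infty)$ with
\begin{equation}\label{eq:weyl}
(H_{x,\pm[0,\infty)}-E)u^\pm=\delta_0,\qquad|u_j^\pm|\le K(x,E)e^{-\gamma|j|/2}.
\end{equation}
Indeed, the Oseledets theorem gives decaying solutions. They can be normalized in this way unless $E$ is one of the countably many half-line eigenvalues. By Egorov's theorem we may fix a compact set $S\subset I$ of positive measure such that
\begin{equation}\label{eq:S}
\sup_{E\in S}|\{x:K(x,E)>K\}|\to0\qquad(K\to\infty).
\end{equation}

\subsection{Boxes without edge states}

\begin{lemma}\label{lem:box}
For each $0<\e<1/8$ there is $c>0$ with the following property. For all large $n$, all $E\in S$ and all $x\in\T$, there is an interval $\Lambda$ with
\[
[-\e Q,\e Q]\cap\Z\subset\Lambda\subset[-2\e Q,2\e Q]
\]
such that the statements below hold with $W=[E-1/Q,E+1/Q]$.
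\begin{enumerate}[label=(\roman*)]
\item For $|t|\le1/Q$, each normalized eigenvector of $H_{x+t,\Lambda}$ with eigenvalue $E'\in W$ is an $e^{-cQ}$-quasimode at $(x+t,E')$.
\item For $|t|\le1/Q$ and Lipschitz $\chi$ supported in $W$, the operator $\widetilde H=H_{x+t,\Lambda}\oplus H_{x+t,\Z\setminus\Lambda}$ satisfies
\[
\|\chi(H_{x+t})-\chi(\widetilde H)\|\le\Lip(\chi)e^{-cQ}.
\]
\item For every interval $J\subset W$ with $|J|\ge e^{-cQ}$,
\[
\int_{|t|\le1/(4Q)}\#\bigl(\sigma(H_{x+t,\Lambda})\cap J\bigr)\,dt\le11\,C_0|J|.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{Step I. Good phases.}
Let $K_0$ be a large constant, to be fixed in Step II, and let $\ell=\lfloor c_1Q\rfloor$ with $c_1<\e$. Call $y\in\T$ \emph{good} if:
\begin{enumerate}[label=(G\arabic*)]
\item $K(y+j\alpha,E)\le K$ for $j\in\{-\ell,0,1,\ell\}$;
\item $\dist(y+j\alpha,Z)\ge K_0/Q$ for $|j|\le\ell$;
\item $\dist(E,\sigma(H_{y,\Lambda'}))\ge K_0/Q$ for $\Lambda'=[-\ell,0]$, $[1,\ell]$ and $[-\ell,\ell]$.
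\end{enumerate}
By \eqref{eq:S} we can fix $K\ge1$ so that (G1) fails on a set of measure less than $\e/10$. Condition (G2) fails on a set of measure $O(c_1K_0)$.

Suppose (G1) holds, and let $\psi$ be a normalized eigenvector violating (G3). Pair $\psi$ with the solutions \eqref{eq:weyl} that start at the two ends of $\Lambda'$. This bounds the end values of $\psi$ by $CK(K_0/Q+e^{-\gamma\ell/2})$. So $\psi$ is an $s$-quasimode at $(y,E)$ with $s=CKK_0/Q$. By \eqref{eq:quasi},
\[
\tr\bigl(\one_{[-\ell,\ell]}\one_{[E-2s,E+2s]}(H_y)\bigr)\ge\tfrac34.
\]
The mean of this trace over $y$ is at most $4C_0s(2\ell+1)=O(c_1KK_0)$. Thus for small $c_1$ the phases that are not good have measure less than $\e/5$.

\smallskip
\textbf{Step II. Decay near a good phase.}
If $y$ is good, then \eqref{eq:weyl} and (G3) give
\[
|G_{y,[1,\ell]}(E;\ell,1)|\le CKQe^{-\gamma\ell/2}.
\]
By Cramer's rule the left side is $\prod_{j=1}^{\ell-1}|a(y+j\alpha)|/\prod_i|E-E_i|$, where the $E_i$ are the eigenvalues of the box. Move $y$ by at most $2/Q$ and $E$ by at most $1/Q$. By (G2) and (G3), each factor changes by a relative amount $O(1/K_0)$. We fix $K_0$ so large that the entry stays below $e^{-\gamma\ell/4}$ for large $n$. The same holds for the corner entry of $[-\ell,0]$. The resolvent identity and (G3) then give
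\[
|G_{[-\ell,\ell]}(j,\pm\ell)|\le CQe^{-\gamma\ell/4},\qquad j=0,1,
\]
at the moved phase and energy.

In the spectral representation of $H$, the vectors $\one_W(H)\delta_j$ solve the eigenvalue equation in $j$. Poisson's formula on $[-\ell,\ell]$ therefore yields
\begin{equation}\label{eq:flank}
\|\one_W(H)\delta_j\|\le CQe^{-\gamma\ell/4},\qquad j=0,1.
\end{equation}
Using the two half boxes instead, we get \eqref{eq:flank} also when the bond $(0,1)$ is deleted. Deleting further bonds far outside $[-\ell,\ell]$ has no effect on either argument.

\smallskip
\textbf{Step III. Cutting.}
By \eqref{eq:sep}, the $1/(4Q)$-neighborhoods of the points $x+j\alpha$, $\e Q\le j\le2\e Q$, are disjoint. Their total length exceeds $\e/5$, so one of them contains a good phase. We put the right end of $\Lambda$ at the corresponding $j$, and choose the left end in the same way. By \eqref{eq:flank}, the operator $X=H_{x+t}-\widetilde H$ satisfies
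\[
\|\one_W(H_{x+t})X\|_{HS}+\|X\one_W(\widetilde H)\|_{HS}\le e^{-cQ}.
\]
This proves (i). The difference in (ii) is the double operator integral of $X$ with kernel $(\chi(s)-\chi(s'))/(s-s')$; see \cite{BS}. The kernel is bounded by $\Lip(\chi)$ and vanishes on $W^c\times W^c$, so (ii) follows.

For (iii), let $J'$ be concentric with $J$ and eight times as long. By (i) and \eqref{eq:quasi}, the number of eigenvalues in $J$ is at most $\frac43\tr(\one_\Lambda\one_{J'}(H_{x+t}))$. Integrate over $t$. By \eqref{eq:sep} the phases $x+t+j\alpha$, $j\in\Lambda$, are all distinct, so the integral is at most $\frac43N(J')$.
\end{proof}

\section{Collisions that avoid the zeros}\label{sec:no}

\begin{definition}\label{def:coll}
A \emph{clean collision} consists of a constant $\e_0>0$ and, along a sequence $n\to\infty$, energies $E_n\in S$, phases $x_n$, numbers $Q^{-2}\le\eta_n=o(1/Q)$, unit vectors $\psi_n^\pm$ and intervals $\Gamma_n\subset[-\e_0Q,\e_0Q]$, such that:
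\begin{enumerate}[label=(H\arabic*)]
\item $\psi_n^\pm$ are $\eta_n$-quasimodes at $(x_n,E_n)$, and $\|\one_{|j|>\e Q}\psi_n^\pm\|\to0$ for every $\e>0$;
\item $\liminf\langle\psi_n^+,\dot H_{x_n}\psi_n^+\rangle\ge0\ge\limsup\langle\psi_n^-,\dot H_{x_n}\psi_n^-\rangle$;
\item $\dist(x_n+j\alpha+t,Z)\ge Q^{-2}$ for $j\in\Gamma_n$ and $|t|\le\e_0/Q$;
\item $\|\one_{[-\e_0Q,\e_0Q]\setminus\Gamma_n}\phi_n\|\to0$ whenever $\phi_n$ are $o(1/Q)$-quasimodes at $(x_n,E_n)$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:no}
There is no clean collision.
\end{proposition}

\begin{proof}
Suppose there is one. We pass to subsequences freely.

\smallskip
\textbf{Step I. The cluster.}
For each large $i$, let $\Lambda^i$ be the box given by Lemma \ref{lem:box} for $(x_n,E_n)$ and $\e=4^{-i}$. These boxes are nested. Eigenvalues are Lipschitz in the phase. So by Lemma \ref{lem:box}(iii), for each $K$ and large $n$, the number of eigenvalues of $H_{x_n,\Lambda^i}$ within $K\eta_n$ of $E_n$ is bounded independently of $K$.

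We may therefore assume that, for each $i$, exactly $r_i$ eigenvalues are within $O(\eta_n)$ of $E_n$, while the distance of the others divided by $\eta_n$ tends to infinity. Let $P^i$ be the spectral projection onto these $r_i$ eigenvalues. We claim that
\begin{equation}\label{eq:capture}
\|P^i\phi_n\|\to1\quad\text{if $\phi_n$ are $O(\eta_n)$-quasimodes at $(x_n,E_n)$ and }\|\one_{\Lambda^i}\phi_n\|\to1.
\end{equation}
Indeed, take $\chi$ piecewise linear, equal to $1$ within $K\eta_n$ of $E_n$ and to $0$ beyond $2K\eta_n$. Then $\|\phi_n-\chi(H_{x_n})\phi_n\|\le C/K$. For large $K$ and $n$ we have $\chi(H_{x_n,\Lambda^i})=P^i$. Now apply Lemma \ref{lem:box}(ii) and let $K\to\infty$.

By Lemma \ref{lem:box}(i) and \eqref{eq:capture}, $\|(1-P^i)P^{i+1}\|\to0$. Hence $r_i$ is nonincreasing, and so constant for $i\ge i_1$. It follows that $\|P^i-P^{i_1}\|\to0$ for every $i\ge i_1$. Fix $\Lambda=\Lambda^{i_1}\subset[-\e_0Q,\e_0Q]$ and $P=P^{i_1}$. We have shown that $\Ran P$ concentrates on an interval of length $o(Q)$. Combining this with (H4), we find intervals $\Gamma_n'\subset\Gamma_n\cap\Lambda$ with
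\begin{equation}\label{eq:core}
|\Gamma_n'|=o(Q),\qquad\|(1-\one_{\Gamma_n'})P\|\to0.
\end{equation}

\smallskip
\textbf{Step II. A local minimum.}
In orthonormal bases of $\Ran P$, we may assume that
\[
\eta_n^{-1}P(H_{x_n,\Lambda}-E_n)P\to A,\qquad P\dot H_{x_n}P\to D.
\]
Fix $K$ and let $|T|\le K$. By perturbation theory, the cluster persists at the phase $x_n+T\eta_n$ and its projection is $P+o(1)$. Its eigenvalues are $E_n+\eta_n(\lambda_j(A+TD)+o(1))$, where $\lambda_j$ denotes the $j$-th eigenvalue.

The matrix $D$ is invertible. Otherwise $A+TD$ would have an eigenvalue of modulus at most $\|A\|$ for every $T$, contradicting Lemma \ref{lem:box}(iii) for large $K$. By (H1), (H2) and \eqref{eq:capture}, $D$ is neither positive nor negative definite. So it has eigenvalues of both signs. For large $K$, the top eigenvalue $E^*(t)$ of the cluster at $x_n+t$ is then larger at $t=\pm K\eta_n$ than at $t=0$. It has a local minimum at some $|t_*|<K\eta_n$.

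\smallskip
\textbf{Step III. Separation.}
Work at the phase $x_n+t_*$, and make the hopping terms $a_j$ nonnegative by a diagonal unitary. The function $|a|$ is bounded below by a constant times a power of the distance to $Z$. With $m=|\Gamma_n'|$, (H3) and \eqref{eq:sep} give
\begin{equation}\label{eq:product}
\sum_{j\in\Gamma_n'}\log(C/a_j)\le C\log Q+Cm\log(CQ/m)=o(Q).
\end{equation}

Let $\psi_1,\psi_2$ be real orthonormal eigenvectors in the cluster, with eigenvalues $E_1,E_2$, and put $\delta=|E_1-E_2|\le1$. Let $j$ be the left end of $\Gamma_n'$. Green's identity gives
\[
a_j|\psi_1(j)\psi_2(j+1)-\psi_1(j+1)\psi_2(j)|\le\delta.
\]
So some unit combination $\phi$ of $\psi_1$ and $\psi_2$ has $|\phi(j)|^2+|\phi(j+1)|^2\le\delta/a_j$. Since $\|(H_\Lambda-E_1)\phi\|\le\delta$, the three-term recursion and \eqref{eq:product} give $\|\one_{\Gamma_n'}\phi\|\le\delta^{1/2}e^{o(Q)}$. By \eqref{eq:core} this norm tends to $1$. Therefore $\delta\ge e^{-o(Q)}$.

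\smallskip
\textbf{Step IV. Too much density.}
By Step III, the distance from $E^*(t_*)$ to the other eigenvalues of the box is at least some $g$ with $e^{-o(Q)}\le g\le\eta_n$. Thus $E^*$ is smooth on $|t-t_*|\le g^2$, with second derivative $O(1/g)$, and its derivative vanishes at $t_*$. On this interval $|E^*(t)-E^*(t_*)|\le Cg^3$. Since $g^3\ge e^{-cQ}$ for large $n$, Lemma \ref{lem:box}(iii) gives $2g^2\le Cg^3$. This is false, because $g\to0$.
\end{proof}

\section{Transport and the location of collisions}\label{sec:yes}

\begin{proposition}\label{prop:yes}
If $Z$ lies on at most three orbits, then there is a clean collision.
\end{proposition}

We first fix a subsequence of $n$. If the partial quotients of $\alpha$ are unbounded, we arrange that $q_{n-1}/q_n\to\kappa=0$. If they are bounded, we arrange that $q_{n-1}/q_n\to\kappa$. In this case $\kappa$ is irrational, since $q_{n-1}/q_n$ is the reversed continued fraction. We also arrange that $\sigma_n=\sigma$ is constant and that $\Phi_n(z)$ converges for each $z\in Z$.

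Let $\mathcal Z\subset\T^2$ be the set of these limits. By \eqref{eq:Phi}, zeros on the same orbit have the same limit. So
\[
\#\mathcal Z\le3.
\]
Put $w=(\kappa,1)$ and $\pos(\theta)=\sigma(\theta_1-\kappa\theta_2)$ for $\theta\in\R^2$. Then $\pos(w)=0$. Uniformly for $|j|\le Q$ and $|t|\le1/Q$,
\begin{equation}\label{eq:pos}
\pos\bigl(j(\beta_{n-1},\beta_n)+tQw_n\bigr)=j/Q+o(1).
\end{equation}
Thus $\pos$ measures position along the lattice.

\subsection{The asymptotic velocity}
Let $\mathcal M$ be the algebra of bounded measurable families $X=(X_x)$ with $X_{x+\alpha}=UX_xU^{-1}$, where $(Uu)_j=u_{j+1}$. It has the trace $\tau(X)=\int\langle\delta_0,X_x\delta_0\rangle\,dx$ and the norm $\|X\|_2=\tau(X^*X)^{1/2}$. By the mean ergodic theorem, the averages $\frac1T\int_0^Te^{isH}\dot He^{-isH}ds$ converge in $\|\cdot\|_2$ to a self-adjoint $Y\in\mathcal M$ that commutes with $H$. Each average differs from $\dot H$ by a commutator with $H$. So for every $\delta>0$ we can write
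\begin{equation}\label{eq:split}
\dot H=Y+i[H,X]+\mathcal E,\qquad X,\mathcal E\in\mathcal M,\quad\|\mathcal E\|_2\le\delta.
\end{equation}

Define measures $\mu_E$ on $\T\times\R$ by
\[
\int_\T f(x)\langle\delta_0,(\chi\one_S)(H_x)\,h(Y_x)\delta_0\rangle\,dx=\int\chi(E)\Bigl(\int f(x)h(u)\,d\mu_E(x,u)\Bigr)dE.
\]
The mass of $\mu_E$ lies in $[C_0^{-1},C_0]$ for almost every $E\in S$, and is zero off $S$. Derivatives in $x$ have zero trace, so $\tau(\chi(H)Y)=\tau(\chi(H)\dot H)=0$ for polynomials $\chi$. Hence
\begin{equation}\label{eq:flux}
\int u\,d\mu_E(x,u)=0\qquad\text{for almost every }E.
\end{equation}

Fix a real Lipschitz function $\varphi$ supported in $[-1,1]$ with $\int\varphi^2=1$. Put $\varphi_E(E')=Q\varphi(Q^2(E'-E))$ and $\mu_{n,E}=\int\varphi_E(E')^2\mu_{E'}\,dE'$. For a Borel set $\Omega\subset\R$ put
\[
\Pi_\Omega=\one_S(H)\one_\Omega(Y),\qquad\psi^\Omega_{x,E}=\varphi_E(H_x)(\Pi_\Omega)_x\delta_0.
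\]
Then $\mu_{n,E}(dx\times\Omega)=\|\psi^\Omega_{x,E}\|^2dx$. When $\psi^\Omega_{x,E}\ne0$, its normalization is a $Q^{-2}$-quasimode at $(x,E)$.

\begin{lemma}\label{lem:sample}
Fix $\Omega$ and $0<\e<1/8$, and write $\psi=\psi^\Omega_{x,E}$. Outside a set of pairs $(x,E)$ whose measure with respect to $\|\psi\|^2dx\,dE$ tends to $0$, we have
\begin{equation}\label{eq:typical}
E\in S,\qquad\|\one_{|j|>\e Q}\psi\|\le\e\|\psi\|,\qquad|\langle\psi,(\dot H_x-Y_x)\psi\rangle|\le\e\|\psi\|^2.
\end{equation}
\end{lemma}
\begin{proof}
The first claim holds because the mass of $\mu_{n,E}$ converges in $L^1(dE)$ to that of $\mu_E$.

For the second, write $\Pi_\Omega\delta_0=\phi+\phi'$, where $\phi$ is the restriction to $[-T,T]$. Then $\iint\|\varphi_E(H_x)\phi'\|^2dx\,dE=\int\|\phi'\|^2dx$, which is small for large $T$. For $E\in S$, Lemma \ref{lem:box}(ii) shows that $\varphi_E(H_x)\phi$ is exponentially small outside $[-\e Q,\e Q]$. Apply Chebyshev's inequality.

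For the third, use \eqref{eq:split}. The commutator contributes at most $2Q^{-2}\|X\|\|\psi\|^2$. The remainder satisfies
\[
\iint\|\mathcal E_x\psi\|^2dx\,dE\le\int\|\mathcal E\varphi_E(H)\|_2^2\,dE\le\delta^2,
\]
and $\delta$ is arbitrary.
\end{proof}

Call $(x,E)$ \emph{typical} for $\Omega$ if $\psi\ne0$ and \eqref{eq:typical} holds.

\smallskip
\noindent\textbf{Slow states.}
Suppose that $\Pi_{[-\e,\e]}\ne0$ for every $\e>0$. For $\Omega=[-\e,\e]$, the $x$-marginal of $\|\psi\|^2dx\,dE$ is a nonzero integrable function that does not depend on $n$. By the Riemann--Lebesgue lemma, its image under $x\mapsto q_nx$ tends to a positive multiple of Lebesgue measure. So for large $n$ there is a typical pair $(x,E)$ with $\dist(\Phi_n(x),\mathcal Z)\ge1/10$.

Take $\psi^+=\psi^-=\psi/\|\psi\|$, $\e_0=1/40$ and $\Gamma_n=[-\e_0Q,\e_0Q]$, and let $\e\to0$ slowly with $n$. Then (H1) and (H2) follow from \eqref{eq:typical}, (H3) follows from \eqref{eq:Phi}, and (H4) is empty. This is a clean collision. From now on we may therefore assume that, for some $c_0>0$,
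\begin{equation}\label{eq:fast}
|u|\ge c_0\quad\text{on the support of $\mu_E$, for almost every $E$}.
\end{equation}

\subsection{The transport equation}
Let $\nu_{n,E}$ be the image of $\mu_{n,E}$ under $(x,u)\mapsto(\Phi_n(x),u)$. Put $T_s(\theta,u)=(\theta+sw/u,u)$.

\begin{lemma}\label{lem:transport}
For every $F\in C(\T^2\times\R)$ and $s\in\R$,
\[
\int\bigl|\nu_{n,E+s/Q}(F)-\nu_{n,E}(F\circ T_s)\bigr|\,dE\to0.
\]
If $F$ does not depend on $\theta_2$, the same holds with $q_{n-1}$ in place of $Q$ and $(1,0)$ in place of $w$.
\end{lemma}
\begin{proof}
Let $e_\xi\in\mathcal M$ be multiplication by $e^{2\pi i\xi(x+j\alpha)}$, for $\xi\in\Z$. Let $\Omega\subset[u_0-\e,u_0+\e]$ with $|u_0|\ge c_0$, and write $\Pi=\Pi_\Omega$. Given $\delta>0$, mollify $\Pi$ in $x$ to obtain $\Pi'\in\mathcal M$, of class $C^1$ in norm, with $\|\Pi'\|\le1$ and $\|\Pi'-\Pi\|_2\le\delta$.

For a polynomial $f$ we have $\partial_xf(H)=\mathcal D\dot H$. Here $\mathcal D$ is the divided difference of $f$, evaluated at the commuting operators of left and right multiplication by $H$. It satisfies
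\[
\mathcal DY=f'(H)Y,\qquad\mathcal D[H,X]=[f(H),X],\qquad\|\mathcal D\mathcal E\|_2\le\|f'\|\,\|\mathcal E\|_2,
\]
where $\|f'\|$ is the supremum over the convex hull of $\Sigma$. Insert \eqref{eq:split} into the identity $\tau(\partial_x(e_\xi f(H)\Pi'))=0$. This gives
\begin{equation}\label{eq:kinetic}
\bigl|\tau\bigl(e_\xi\,(2\pi i\xi f+u_0f')(H)\,\Pi\bigr)\bigr|\le\e\,\tau(\Pi)\|f'\|+C\delta\bigl(|\xi|\|f\|+\|f'\|\bigr)+C_\delta\|f\|.
\end{equation}
By approximation, \eqref{eq:kinetic} holds for all $f\in C^1$.

Fix $m\in\Z^2$ and take $\xi=m_1q_{n-1}+m_2q_n$ and $h=s/(Qu_0)$. For smooth $\chi$ with $|\chi|\le1$, apply \eqref{eq:kinetic} to
\[
f(E)=\int_0^he^{2\pi i\xi r}\chi(E+u_0r)\,dr.
\]
We have $2\pi i\xi f+u_0f'=e^{2\pi i\xi h}\chi(\cdot+s/Q)-\chi$. Also $\|f\|\le|h|\to0$, while $|\xi h|$ and $\|f'\|$ are bounded. Hence $g(E)=\int_{\T\times\Omega}e^{2\pi i\xi x}d\mu_E$ satisfies
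\[
\limsup_n\|g(\cdot+s/Q)-e^{2\pi i\xi h}g\|_{L^1}\le C\e\,\tau(\Pi),
\]
with $C$ depending only on $m$, $s$ and $c_0$. Convolution in $E$ preserves this bound, so it holds for $\mu_{n,E}$ as well.

Now $\xi h\to s\,m\cdot w/u_0$. Sum over a partition of the range of $u$ into such sets $\Omega$, use $\sum\tau(\Pi_\Omega)\le1$, and let $\e\to0$. This proves the lemma for $F=e^{2\pi im\cdot\theta}F_0(u)$, and by density for all $F$. For the last assertion take $m_2=0$ and $h=s/(q_{n-1}u_0)$.
\end{proof}

\subsection{Four meeting points}
Let $\nu_{n,E}^\pm$ be the restrictions of $\nu_{n,E}$ to $\pm u>0$. Along a subsequence,
\[
\int\nu_{n,E}^+\otimes\nu_{n,E}^-\,dE\longrightarrow\varpi
\]
weakly. By \eqref{eq:flux} and \eqref{eq:fast}, $\varpi\ne0$. The masses of $\nu_{n,E}$ are at most $C_0$, and $dE$ is translation invariant. So Lemma \ref{lem:transport} shows that $\varpi$ is invariant under
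\begin{equation}\label{eq:flow}
(\theta,u,\theta',u')\mapsto(\theta+sw/u,\ u,\ \theta'+sw/u',\ u').
\end{equation}
Likewise, its marginal in $(\theta_1,u,\theta_1',u')$ is invariant under adding $(s/u,s/u')$ to $(\theta_1,\theta_1')$. Let $\mathcal K\subset\T^2\times\T^2$ be the projection of the support of $\varpi$. It is compact. We write $B(\zeta,\delta)$ for closed balls in $\T^2$.

\begin{lemma}\label{lem:four}
One of the following holds.
\begin{enumerate}[label=(\Alph*)]
\item $(\zeta,\zeta)\in\mathcal K$ for some $\zeta\notin\mathcal Z$.
\item There are $\zeta\in\mathcal Z$ and $0<\delta<1/4$, with $B(\zeta,\delta)\cap\mathcal Z=\{\zeta\}$, such that each $(\theta,\theta')\in\mathcal K\cap B(\zeta,\delta)^2$ satisfies
\[
\pos(\theta-\zeta)=\rho\pos(\theta'-\zeta)\quad\text{for some }\rho\in[\tfrac14,4].
\]
Moreover, $\mathcal K$ has points arbitrarily close to $(\zeta,\zeta)$ with $\pos(\theta-\zeta)>0$.
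\end{enumerate}
\end{lemma}

\begin{proof}
For $u>0>u'$ put $r=\dfrac{1/u}{1/u-1/u'}\in(0,1)$.

\smallskip
\textbf{Case 1: $\kappa=0$.}
Two points of a circle moving with speeds $1/u$ and $1/u'$ meet repeatedly, and consecutive meeting points differ by $r$. So there are at least two meeting points. Applied to the first marginal, this gives points in the support of $\varpi$ with $\theta_1=\theta_1'$, for two different values of $\theta_1$. The flow \eqref{eq:flow} fixes $\theta_1$ and $\theta_1'$. Applying the same remark to $(\theta_2,\theta_2')$, we find four diagonal points in $\mathcal K$. Since $\#\mathcal Z\le3$, (A) holds.

\smallskip
\textbf{Case 2: $\kappa$ irrational.}
Suppose (A) fails. By \eqref{eq:flow}, each point of $\mathcal K$ lies on a coset, contained in $\mathcal K$, of the torus $G\subset\T^4$ that is the closure of $\R(w/u,w/u')$. The line $\R w$ is dense in $\T^2$. So the three homomorphisms $\theta$, $\theta'$ and $\theta-\theta'$ map $G$ onto $\T^2$. The coset therefore meets the diagonal in a translate of the kernel of $\theta-\theta'$. Since (A) fails, this kernel has $d\le3$ elements.

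Thus $G$ is two-dimensional, and its Lie algebra is $\{(R\xi,(R-1)\xi):\xi\in\R^2\}$ for a real matrix $R$ with $Rw=rw$. Since $\pos$ has kernel $\R w$, we have $\pos\circ R=r^*\pos$, where $r^*$ is the other eigenvalue. The coverings $\theta$ and $\theta'$ have degrees $d|\det R|$ and $d|\det(R-1)|$. These are at least $1$, so
\[
r\,|r^*|\ge\tfrac13,\qquad(1-r)\,|1-r^*|\ge\tfrac13.
\]
If $0\le r^*\le1$, multiplying these gives $\frac1{16}\ge\frac19$. Hence $r^*\le-\frac13$ or $r^*\ge\frac43$. In both cases $r^*/(r^*-1)\in[\frac14,4]$.

Choose small disjoint balls around the points of $\mathcal Z$. By compactness there is $\delta>0$ such that $\theta$ lies in one of them whenever $(\theta,\theta')\in\mathcal K$ and $\xi=\theta-\theta'$ has $|\xi|\le2\delta$. We take $\delta$ smaller than the radii. For such a point consider the path
\[
(\theta-tR\xi,\ \theta'-t(R-1)\xi),\qquad0\le t\le1.
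\]
It lies in $\mathcal K$, and the difference of its components is $(1-t)\xi$. So its first component stays in one ball, and it ends at the center $\zeta$ of that ball. In local coordinates, $\theta-\zeta=R\xi$ and $\theta'-\zeta=(R-1)\xi$. This gives the ratio $\rho=r^*/(r^*-1)$. Finally, choose $\zeta$ with $(\zeta,\zeta)\in\mathcal K$. The coset through this point contains the points required in (B), because $r^*\ne0$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:yes}}
Fix a small $\e>0$. In case (A), let $\mathcal O=\mathcal O'=B(\zeta,\e)$. In case (B), choose closed balls $\mathcal O,\mathcal O'\subset B(\zeta,\e)$ and $\rho_0>0$ such that $\mathcal O\times\mathcal O'$ is centered at a point of $\mathcal K$ and $\pos(\cdot-\zeta)>4\rho_0$ on $\mathcal O\cup\mathcal O'$. In both cases there is $c_\e>0$ such that, for large $n$, the set
\[
A_n=\{E:\ \nu_{n,E}^+(\mathcal O)\ge c_\e,\ \nu_{n,E}^-(\mathcal O')\ge c_\e\}
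\]
has measure at least $c_\e$. Here and below we omit the variable $u$.

By Lemma \ref{lem:sample}, for all $E\in A_n$ outside a set of measure $o(1)$ there are $x\in\Phi_n^{-1}\mathcal O$ and $x'\in\Phi_n^{-1}\mathcal O'$ with the following property: $(x,E)$ is typical for $(0,\infty)$, and $(x',E)$ is typical for $(-\infty,0)$. By Lemma \ref{lem:bohr},
\[
x'=x+k\alpha+t',\qquad|k|\le4\e Q,\quad|t'|\le4\e/Q.
\]
Let $\psi^+$ and $\psi^-$ be the normalizations of $\psi_{x,E}^{(0,\infty)}$ and $U^{-k}\psi_{x',E}^{(-\infty,0)}$. Both are $(Q^{-2}+C\e/Q)$-quasimodes at $(x,E)$. Both have norm at most $\e$ outside $[-5\e Q,5\e Q]$. Also $\pm\langle\psi^\pm,\dot H_x\psi^\pm\rangle\ge-2\e$. If $\e\to0$ slowly with $n$, this gives (H1) and (H2). It remains to arrange (H3) and (H4).

\smallskip
\textbf{Case (A).}
Take $\e_0\le\frac14\dist(\zeta,\mathcal Z)$ and $\Gamma_n=[-\e_0Q,\e_0Q]$. Then (H3) follows from \eqref{eq:Phi}, and (H4) is empty.

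\smallskip
\textbf{Case (B).}
We show that there is no spectral weight to the left of the two states. Put
\[
\begin{aligned}
\mathcal L&=\{\theta\in B(\zeta,\delta):\pos(\theta-\zeta)\le\rho_0\},\\
\mathcal L'&=\{\theta\in B(\zeta,\delta/4):\pos(\theta-\zeta)\le\rho_0/2\}.
\end{aligned}
\]
By (B), the compact sets $\mathcal O\times\mathcal L$ and $\mathcal L\times\mathcal O'$ do not meet $\mathcal K$. By the definition of $A_n$, it follows that $\int_{A_n}\nu_{n,E}(\mathcal L)\,dE\to0$.

Let $s_0=c_0\delta/2$. Choose a continuous $F(\theta)$ with $\one_{\mathcal L'}\le F\le\one_{\mathcal L\cap B(\zeta,\delta/2)}$. Then $F\circ T_s\le\one_{\mathcal L}$ for $|s|\le s_0$ and $|u|\ge c_0$. Lemma \ref{lem:transport} gives
\[
\int_{A_n}\int_{-s_0}^{s_0}\nu_{n,E+s/Q}(\mathcal L')\,ds\,dE\to0.
\]
Let $W_E=[E-s_0/(2Q),E+s_0/(2Q)]$. By the Lebesgue density theorem, $QN(W_E\setminus S)\to0$ for almost every $E\in S$. So in the construction above we may choose $E$ such that, in addition,
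\begin{equation}\label{eq:left}
Q\int_{\Phi_n^{-1}\mathcal L'}\|\one_{W_E}(H_y)\delta_0\|^2\,dy=o(1).
\end{equation}

Take $\e_0=\delta/16$, assume $\e\le\e_0$, and set
\[
\Gamma_n=\{j:\ |j|\le\e_0Q,\ \pos(\Phi_n(x)-\zeta)+j/Q\ge\rho_0/4\}.
\]
Let $|j|\le\e_0Q$ and $|t|\le\e_0/Q$. By \eqref{eq:Phi}, the point $\theta=\Phi_n(x+j\alpha+t)$ lies in $B(\zeta,\delta/4)$. We use \eqref{eq:pos} for large $n$. If $j\in\Gamma_n$, then $\pos(\theta-\zeta)\ge\rho_0/8$. So $\theta$ stays away from $\mathcal Z$, which gives (H3). If $j\notin\Gamma_n$, then $\theta\in\mathcal L'$.

By \eqref{eq:sep} and \eqref{eq:left}, averaging over $|t|\le\e/Q$ yields, for large $n$, such a $t$ with
\[
\|\one_{[-\e_0Q,\e_0Q]\setminus\Gamma_n}\one_{W_E}(H_{x+t})\|_{HS}\le\e.
\]
Now let $\e\to0$ slowly. Any $o(1/Q)$-quasimode at $(x,E)$ is then within $o(1)$ of $\Ran\one_{W_E}(H_{x+t})$. This gives (H4) and completes the proof. \qed

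\section{Proof of Theorem \ref{thm:three}}\label{sec:end}

If $L$ were positive at an interior point of $\Sigma$, Propositions \ref{prop:no} and \ref{prop:yes} would contradict each other. This proves the first assertion.

Suppose now that $a$ has a zero. Since $\Sigma$ is compact and has no isolated points, it suffices to show that $L$ cannot vanish on an open interval. This is a form of Dombrowski's theorem \cite{Do}, and we derive it from Kotani's identity \cite{Si}.

Suppose $L=0$ near a compact interval $J$ of positive length. By the reflection principle, $L(E+i\e)\le C\e$ for $E\in J$. For $z=E+i\e$, let $m(x)=\langle\delta_1,(H_{x,[1,\infty)}-z)^{-1}\delta_1\rangle$. Then
\[
m(x-\alpha)^{-1}=v(x)-z-|a(x)|^2m(x),\qquad L(z)=-\int\log|am|\,dx.
\]
Taking imaginary parts in the first identity, then logarithms, and integrating, we get
\[
2L(z)=\int_\T\log\Bigl(1+\frac{\e}{|a(x)|^2\Im m(x)}\Bigr)dx.
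\]
For each $x$ we have $\int_J\Im m\,dE\le\pi$. Average over $E\in J$ and use the convexity of $s\mapsto\log(1+c/s)$. This gives
\[
2C\e\ge\int_\T\log\Bigl(1+\frac{\e|J|}{\pi|a(x)|^2}\Bigr)dx.
\]
Divide by $\e$ and let $\e\to0$. By Fatou's lemma, $\int|a|^{-2}dx<\infty$. This is impossible for an analytic function with a zero. Hence $\Sigma$ is a Cantor set. \qed

\end{document}
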